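\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Isolated singularities of embedded minimal surfaces]{Isolated Singularities of Embedded Minimal Surfaces with Multiplicity One Tangent Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a properly embedded minimal surface in a punctured ball of $\R^3$ is asymptotic at the puncture to a cone of multiplicity one. We show that the puncture is removable, unless the cone consists of six or more half-planes with a common boundary. Without assuming that the tangent cone is unique, we show that it is never a union of two or more planes in general position. No bound on the genus, index, curvature or density is assumed.
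\end{abstract}

\maketitle

\section{Introduction}

Limits of embedded minimal disks in a ball can have non-removable singularities. In \cite{CM}, Colding and Minicozzi gave an example with one singular point. After work of Dean \cite{D} and Khan \cite{Kh}, Hoffman and White \cite{HW} and Kleene \cite{Kl} showed that the singular set can be a Cantor set. These limits are laminations, and they have infinite area near each singularity. The Isolated Singularities Conjecture of Gulliver and Lawson (see \cite{GL, MPR}) says that a \emph{properly} embedded minimal surface cannot have even one singular point: if $M$ is properly embedded and minimal in $B_1\setminus\{0\}\subset\R^3$, then $\overline M$ is smooth at $0$.

The conjecture is known when $M$ has finite topology \cite{G}, when $M$ is stable \cite{GL}, and, by Meeks, P\'erez and Ros \cite{MPR}, when $M$ has finite genus or $|A_M|(z)\le C/|z|$. What must be excluded is a sequence of handles that accumulate at $0$ and are much smaller than their distance to $0$. The obvious candidate starts from a cone made of flat sectors, such as a union of planes, and replaces each singular ray by a row of Scherk-type handles. At infinity this does happen, as Scherk's singly periodic surface shows; see Meeks and Wolf \cite{MW} and Bi \cite{B} for the corresponding uniqueness theorems. Recently, De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS} constructed immersed minimal hypersurfaces in smooth metrics with an isolated singularity of infinite topology. Their tangent cones are planes of higher multiplicity.

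In this paper we treat cones of multiplicity one. Every tangent cone of $M$ at $0$ consists of finitely many flat sectors, with integer multiplicities, meeting along rays. Call a ray \emph{ordinary} if exactly four sectors meet along it, each with multiplicity one. The main theorem is:

\begin{theorem}\label{main}
Let $M$ be a properly embedded minimal surface in $B_1\setminus\{0\}$ with $0\in\overline M$, and let $\CC$ be a tangent cone of $M$ at $0$.
\begin{enumerate}
\item[(A)] If $\CC$ is the only tangent cone, then it has no ordinary ray.
\item[(B)] If $\CC$ is the only tangent cone and has multiplicity one, then either $\overline M$ is smooth at $0$, or $\CC$ consists of an even number, at least six, of half-planes with a common boundary.
\item[(C)] Whether or not it is unique, $\CC$ is not a sum of two or more distinct planes of which no three contain a common line.
\end{enumerate}
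\end{theorem}

This does not settle the conjecture. Cones without an ordinary ray, such as multiple planes, remain open, and (A) and (B) assume uniqueness of the tangent cone. On the other hand, the density may be arbitrarily large, and in (A) the multiplicities away from the ray are arbitrary.

The theorem follows from a regularity result for varifolds. Let $\VV(U)$ be the class of stationary integral $2$-varifolds in an open set $U\subset\R^3$ that have no boundary mod $2$.

\begin{theorem}\label{ray}
Let $V\in\VV(B_1)$, and let $\CC$ be a tangent cone of $V$ at $0$. Suppose that $\CC$ is the only tangent cone, or that $\CC$ is a sum of planes as in (C). Then each ordinary ray of $\CC$ has a conical neighborhood in which, near $0$, $V$ is the sum of two smooth minimal surfaces crossing transversally along a curve that ends at $0$.
\end{theorem}

It follows that Theorem \ref{main} also holds at each point of any $V\in\VV(B_1)$ whose singular set is totally disconnected, for instance a Cantor set.

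The closest earlier regularity theorems are those of Simon \cite{S} and Becker-Kahn \cite{BK}. They assume, respectively, that the singular set has no large gaps and that the varifold is a two-valued graph. Either hypothesis excludes Scherk handles from the start. Our approximation by graphs follows the stopping time arguments of that literature. The count that gives (B) is the one in Melchior's proof of the Sylvester--Gallai theorem \cite{Me}.

Throughout, points of $\R^3$ are written $z=(x,y)$ with $x\in\R^2$ and $y\in\R$, and $B_s(z)$ is an open ball. The unit normal of a tangent plane is $\nu$, and $\nu_y$ is its last component. We write $|G|$ for the multiplicity one varifold of a surface $G$, and $\|V\|$ for the area measure of $V$. The distance between two varifolds in $U$ is the supremum of $|V(f)-V'(f)|$ over functions $f$ of point and plane, compactly supported over $U$, with $|f|\le1$ and $\operatorname{Lip}f\le1$.

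\section{The first variation}

We will use the monotonicity formula and the following results.
\begin{enumerate}
\item[(V1)] A sequence in $\VV(U)$ with locally bounded area has a subsequence converging to an element of $\VV(U)$ (Allard \cite{A}, and White \cite{W} for the mod $2$ condition).
\item[(V2)] The supports then converge locally in Hausdorff distance, and the convergence is smooth near regular points of the limit that have multiplicity one \cite{A}.
\item[(V3)] A stationary integral $1$-varifold in a planar domain or in $S^2$ is a locally finite network of geodesic arcs. At each vertex the unit tangents, counted with multiplicity, sum to zero (Allard and Almgren \cite{AA}).
\end{enumerate}
For the cross section of a cone or a cylinder in $\VV$, the total multiplicity at each vertex is even. Four unit vectors in a plane with sum zero form two opposite pairs. So near an ordinary ray a cone is a sum of two planes.

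A surface $M$ as in Theorem \ref{main} defines an element of $\VV(B_1)$ (cf.\ \cite{HL}). Indeed, let $f(s)=\int_{M\cap\partial B_s}|z^T|$. The divergence theorem gives $f(r)-f(s)=2\operatorname{Area}(M\cap B_r\setminus B_s)$, and the coarea formula gives $f'\ge 2f/s$. Hence $\operatorname{Area}(M\cap B_s)=f(s)/2=O(s^2)$. Cutting off near $0$ now shows that $|M|$ is stationary in $B_1$ and has no boundary mod $2$.

We also need the first variation of a graph. Let $\Pi$ be a plane with unit normal $n$, and put $W(q)=\sqrt{1+|q|^2}$ and $a=DW$. The graph $G$ of a Lipschitz function $u$ on $\Pi$ satisfies
\[
\delta|G|(Y)=\int F(\sigma,u,\nabla u)\,d\sigma,\qquad F(\sigma,v,q)=W(q)\,\dv_{T_q}Y(\sigma+vn),
\]
where $T_q$ is the plane of slope $q$. Let $p$ solve the minimal surface equation $\dv a(\nabla p)=0$ near the projection of $\spt Y$. Suppose $|\nabla u|,|\nabla p|\le1$, and put $w=u-p$. Then
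\begin{align}\label{taylor}
\delta|G|(Y)={}&\int Da(\nabla p)\nabla w\cdot\nabla f_Y
+\int\Big[F(\sigma,u,\nabla u)-F(\sigma,u,\nabla p)-F_q(\sigma,u,\nabla p)\cdot\nabla w\Big]\\
&+O\Big(\|Y\|_{C^3}\int (w^2+|w||\nabla w|)\Big),\notag
\end{align}
where $f_Y=(n-\nabla p)\cdot Y$ is evaluated on the graph of $p$. This is Taylor's formula for $F$ at $(p,\nabla p)$. The constant term vanishes because $p$ is minimal. To identify the linear term for smooth $w$, differentiate the identity $\delta|G|(Y)=\int a(\nabla u)\cdot\nabla[(n-\nabla u)\cdot Y]$ at $u=p$. The general case follows by approximation. Note that the linear term is zero when $Y$ is tangent to the graph of $p$.

\section{An outline of the proof}

Fix distinct planes $\Pi_1,\Pi_2$ containing the $y$-axis, and let $X=|\Pi_1|+|\Pi_2|$. We study a varifold close to $X$ in the long tube
\[
U_L=\{|x|<4,\ |y|<L+4\},\qquad L\ge1.
\]
For an interval $J$ of the axis we will define a number $T(J)$, which measures the integral over $J$ of the size of the handles. The bulk of the work is to show that this size cannot decrease much along the tube.

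\begin{lemma}\label{harnack}
There is $C_0$, depending only on $X$, with the following property. For each $L\ge1$ there is $\epsilon>0$ such that if $V\in\VV(U_L)$ is within $\epsilon$ of $X$, and $J\subset[-L,L]$ is an interval of length one, then:
\begin{enumerate}
\item[(a)] $T([-L,L])\le C_0\,L\,T(J)$.
\item[(b)] If $T(J)=0$, then in $\{|x|<1/2,\ |y|<L\}$ the varifold $V$ is the sum of two smooth minimal graphs over $\Pi_1$ and $\Pi_2$, which cross transversally.
\end{enumerate}
\end{lemma}

It is essential that $C_0$ is independent of $L$. Handles along an ordinary ray would have to shrink faster than linearly as they approach $0$, and (a) forbids this.

The lemma comes from two first variation identities. Dilating the cross sections shows that $\int\nu_y^2$ equals the area saved by the handles. Translating along the axis then shows that this quantity, per unit length, is constant. The difficulty is that the handles may be far smaller than any power of the distance from $V$ to $X$, so errors of the usual size would hide them. We therefore apply the identities relative to a pair of exact minimal graphs. We improve the pair repeatedly, until the handles account for a definite part of the remaining error.

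\section{Definitions}

Let $V\in\VV(U_L)$ be within $\epsilon$ of $X$. Fix a small $\eta>0$, depending only on $X$. Consider the half-open dyadic intervals $I$ of length $\ell_I\le2^{-10}$ that meet $[-L-3,L+3]$, and let $y_I$ be the midpoint of $I$. Call $I$ \emph{good} if there is a \emph{center} $x_I\in\R^2$, with $|x_I|\le1$, such that $\ell_I^{-1}(V-(x_I,y_I))$ is at distance less than $\eta$ from $X$ in $B_{100}$.

The maximal intervals that are not good are the \emph{stopping intervals}. They are disjoint, and their lengths tend uniformly to zero with $\epsilon$. We take
\[
T(J)=\sum\{\ell_I^2 : I \text{ is a stopping interval meeting } J\}.
\]

Let $n_i$ be a unit normal of $\Pi_i$, let $\pi_i$ be the orthogonal projection to $\Pi_i$, and let $(\xi,y)$ be orthonormal coordinates on $\Pi_i$. For $1\le t\le2$ we take
\[
J_t=(-L-t,L+t),\qquad Q_t=\{|\xi|<t,\ y\in J_t\}.
\]
A \emph{$\kappa$-pair} on $Q_t$ is a pair $p=(p_1,p_2)$, where $p_i$ solves the minimal surface equation on $Q_t\subset\Pi_i$ and $\|p_i\|_{C^5}\le\kappa$. The number $\kappa$ will always be small. The functions
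\[
h_i(z)=z\cdot n_i-p_i(\pi_iz),\qquad h=(h_1,h_2),
\]
together with $y$, are then coordinates on $\{|x|<1,\ y\in J_t\}$. We denote the coordinate vector fields by $Z_1,Z_2,Z$. The graph of $p_i$ is $\{h_i=0\}$, and $Z=e_y+O(\kappa)$.

Constants $c,C$ depend only on $X$. Further dependence is shown by a subscript.

\section{Preliminary Results}

The first lemma approximates $V$ by two Lipschitz graphs. It is proved in the Appendix, as is the second.

\begin{lemma}\label{sheets}
For each small $\theta>0$ there is $c_\theta>0$ such that the following holds for small $\epsilon$. There are $\frac12$-Lipschitz functions $u_i$ on $\Pi_i$, with graphs $G_i$, and disjoint sets $N_i\subset G_i$ of regular multiplicity one points of $V$, with these properties. In $\{|x|<3,\ |y|<L+3\}$, call the union of $\spt V\setminus(N_1\cup N_2)$, $G_1\setminus N_1$ and $G_2\setminus N_2$ the \emph{core}. Let $b$ be the sum of the restrictions of $\|V\|$, $\mathcal H^2$ and $\mathcal H^2$ to these three sets.
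\begin{enumerate}
\item[(a)] Over a stopping interval $I$, the core is within $C\ell_I$ of both $G_1$ and $G_2$, and $b(\{y\in I\})\le C\ell_I^2$. The rest of the core lies in $G_1\cap G_2$ and has $b$-measure zero.
\item[(b)] Each stopping interval $I$ is of one of two kinds. For the \emph{first kind}, there is a point $z=(x,y_I)$ within $C\ell_I$ of both graphs with
\[
\int_{B_{150\ell_I}(z)}\nu_y^2\,d\|V\|\ge c_\theta\ell_I^2 .
\]
For the \emph{second kind}, $b(\{y\in I\})\le C\theta\ell_I^2$, and for some $i$ we have $|\nabla u_i|\ge c$ on a subset of $\{y\in I\}$ of area at least $c\ell_I^2$.
\item[(c)] The core lies in $\{|x|<1/8\}$, and $\|u_i\|_{H^1(Q_2)}\to0$ as $\epsilon\to0$.
\end{enumerate}
\end{lemma}

Thus the total variation of $V-|G_1|-|G_2|$ is at most $b$, and $u_i$ solves the minimal surface equation wherever its graph is away from the core. For a pair $p$ on $Q_t$ we put $w_i=u_i-p_i$ and
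\[
\EE(p,t)=T(J_t)+\sum_i\int_{Q_t}\big(w_i^2+|\nabla w_i|^2\big).
\]
The next lemma replaces $p$ by a pair for which the height term is negligible.

\begin{lemma}\label{replace}
Let $p$ be a $\kappa$-pair on $Q_t$, with $\EE(p,t)\le E$ and $E$ small. Put $\delta=E^{1/100}$. Then there are solutions $p_i'$ of the minimal surface equation on $Q_{t-2\delta}$ such that, on this set,
\[
\|u_i-p_i'\|_{L^2}\le CE^{3/5},\qquad\|\nabla(u_i-p_i')\|_{L^2}\le CE^{1/2},\qquad\|p_i'-p_i\|_{C^5}\le CE^{2/5}.
\]
\end{lemma}

We now derive the two identities. Let $p$ be a $\kappa$-pair on $Q_t$, let $\delta>0$ be small, and assume that
\begin{equation}\label{near}
\text{the core over }J_{t-\delta/2}\text{ lies in }\{|h|\le\delta^2/2\}.
\end{equation}
On the region $\{|h|\le\delta^2\}$ define measures
\[
\Ss=(\nu\cdot Z)^2\,\|V\|,\qquad
\Aa=\sum_iR_i\,d\xi\,dy+\Big(\|V\|-\sum_i\mathcal H^2\llcorner G_i\Big).
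\]
Here $d\xi\,dy$ is lifted to $G_i$, and
\[
R_i=W(\nabla u_i)-W(\nabla p_i)-a(\nabla p_i)\cdot\nabla w_i\ge c|\nabla w_i|^2 .
\]
So $\Aa$ is the excess area of $V$ over the pair, and $\Ss$ is its tilt in the direction of the axis. Put $H^2=\sum_i\int_{Q_t}w_i^2$ and
\[
\RR=(\kappa+\delta)\,\EE(p,t)+\delta^{-5}H\,\EE(p,t)^{1/2}.
\]

\begin{lemma}\label{identity}
Let $\varphi(y),\psi(y)$ be supported in $J_{t-\delta}$, with $|\psi|\le\Lambda$ and $|\varphi^{(k)}|,|\psi^{(k+1)}|\le\Lambda\delta^{-k}$ for $0\le k\le3$. Then
\[
\Big|\int(\varphi+\psi')\,d\Aa+\int(\varphi-\psi')\,d\Ss\Big|\le C\Lambda\RR .
\]
\end{lemma}

\begin{proof}
We may take $\Lambda=1$. Call a point of $Q_{t-\delta}$ \emph{far} if the point of $G_i$ above it is outside $\{|h|\le\delta^2\}$. By (\ref{near}), both $u_i$ and $p_i$ solve the minimal surface equation within distance $c\delta^2$ of the far set. Caccioppoli's inequality gives
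\begin{equation}\label{far}
\int_{\text{far}}|\nabla w_i|^2\le C\delta^{-4}H^2 .
\end{equation}

Let $\chi$ be a fixed cutoff, equal to $1$ near $0$, such that $\chi(h)$ vanishes for $|x|\ge1/2$. We take
\[
Y=\chi(h)\big(\varphi(y)(h_1Z_1+h_2Z_2)+\psi(y)Z\big).
\]
This field is tangent to both graphs $\{h_i=0\}$, and $\|Y\|_{C^k}\le C\delta^{-k}$ for $k\le3$. On $\{|h|\le\delta^2\}$ we have $DY=\operatorname{diag}(\varphi,\varphi,\psi')+O(\kappa+\delta)$. So on a plane with normal $\nu$ the tangential divergence of $Y$ is
\begin{equation}\label{div}
(\varphi+\psi')+(\varphi-\psi')(\nu\cdot Z)^2+O(\kappa+\delta).
\end{equation}
The bound on the error holds in $C^2$ as a function of $\nu$.

Stationarity gives
\[
0=\sum_i\delta|G_i|(Y)+\int\dv Y\,d\big(V-|G_1|-|G_2|\big).
\]
In the last integral we substitute (\ref{div}). The error is at most $C(\kappa+\delta)T(J_t)$ by Lemma \ref{sheets}(a).

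To each $\delta|G_i|(Y)$ we apply (\ref{taylor}). The linear term vanishes, and the last term is at most $C\delta^{-3}H\,\EE(p,t)^{1/2}$. By (\ref{far}), the bracket contributes at most $C\delta^{-5}H^2$ on the far set. On the remaining set we substitute (\ref{div}) into the bracket. Since $dh_i(Z)=0$, the function $(\nu\cdot Z)^2W(q)$ vanishes to second order at $q=\nabla p_i$. Hence the bracket equals
\[
(\varphi+\psi')R_i+(\varphi-\psi')(\nu\cdot Z)^2W(\nabla u_i)+O\big((\kappa+\delta)|\nabla w_i|^2\big).
\]
Adding these contributions gives the lemma.
\end{proof}

\begin{corollary}\label{two}
Let $\varphi$ be supported in $J_{t-\delta}$, with $|\varphi^{(k)}|\le\Lambda\delta^{-k}$ for $0\le k\le 3$. If $\varphi\ge0$, then
\begin{equation}\label{dilation}
\sum_i\int_{Q_{t-\delta}}\varphi\,|\nabla w_i|^2+\int\varphi\,d\Ss\le C\int\varphi\,db+C\Lambda\RR .
\end{equation}
If instead $\int\varphi\,dy=0$, then
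\begin{equation}\label{translation}
\Big|\int\varphi\,d\Ss\Big|\le C_L\Lambda\RR .
\end{equation}
\end{corollary}

\begin{proof}
For (\ref{dilation}) take $\psi=0$, and use (\ref{far}) and $\Aa\ge c\sum_i|\nabla w_i|^2\,d\xi\,dy-b$. For (\ref{translation}) take the compactly supported $\psi$ with $\psi'=-\varphi$.
\end{proof}

\section{Proof of Lemma \ref{harnack}}

We will choose $\theta$ and $C_0$ depending only on $X$. After that we choose $\kappa$, $E_0$ and $\epsilon$, in this order, depending also on $L$.

\begin{lemma}\label{step}
Let $p$ be a $\kappa$-pair on $Q_t$. Suppose that $\EE(p,t)\le E\le E_0$ and $E\ge C_0L\,T(J)$. Put $\delta=E^{1/100}$, and suppose $t-7\delta\ge1$. Then the pair $p'$ of Lemma \ref{replace} satisfies $\EE(p',t-7\delta)\le E/2$.
\end{lemma}

\begin{proof}
We apply Corollary \ref{two} to the $2\kappa$-pair $p'$ on $Q_{t-2\delta}$. In this proof $w_i$, $h$, $\Ss$ and $\RR$ refer to $p'$.

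Stopping intervals meeting $J_t$ have length at most $E^{1/2}$. Since $w_i$ is Lipschitz, $\sup|w_i|\le C\|w_i\|_{L^2}^{1/2}\le CE^{3/10}$. So the core, and the balls in Lemma \ref{sheets}(b), lie in $\{|h|\le CE^{3/10}\}$ over the intervals considered below. In particular (\ref{near}) holds. Also,
\[
\RR\le C(\kappa+\delta+E^{1/20})E .
\]

First apply (\ref{dilation}) to a bump function $\varphi_J$ supported in $J$, with $0\le\varphi_J\le2$ and integral one. This gives
\[
\int\varphi_J\,d\Ss\le CT(J)+C\RR .
\]
Next let $0\le\varphi_1\le1$ be a cutoff supported in $J_{t-3\delta}$ and equal to $1$ on $J_{t-4\delta}$. Applying (\ref{translation}) to $\varphi_1-(\int\varphi_1\,dy)\varphi_J$ gives
\begin{equation}\label{Sbound}
\Ss(\{y\in J_{t-4\delta}\})\le CL\,T(J)+C_L\RR .
\end{equation}

Write $T=T_1+T_2$, according to the kind of the stopping intervals. For small $\kappa$, the ball attached to an interval $I$ of the first kind has $\Ss$-measure at least $c_\theta\ell_I^2/2$. Among such intervals meeting $J_{t-5\delta}$, select a family greedily by length so that the concentric intervals $300I$ are disjoint. Each of the intervals is then contained in $900I'$ for some selected $I'$ that is at least as long. As stopping intervals are disjoint, those assigned to $I'$ contribute at most $900\ell_{I'}^2$ to $T_1$. So (\ref{Sbound}) gives
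\begin{equation}\label{T1}
T_1(J_{t-5\delta})\le C_\theta L\,T(J)+C_{\theta,L}\RR .
\end{equation}

Now apply (\ref{dilation}) to a cutoff supported in $J_{t-5\delta}$ and equal to $1$ on $J_{t-6\delta}$. Lemma \ref{sheets} and $T_2(J_t)\le E$ give
\begin{equation}\label{D}
\sum_i\int_{Q_{t-6\delta}}|\nabla w_i|^2\le CT_1(J_{t-5\delta})+C\theta E+C\RR .
\end{equation}
For small $\kappa$, we have $|\nabla w_i|\ge c/2$ wherever $|\nabla u_i|\ge c$. So $T_2(J_{t-7\delta})$ is at most $C$ times the left side of (\ref{D}). Altogether,
\[
\EE(p',t-7\delta)\le C_\theta L\,T(J)+C\theta E+C_{\theta,L}\RR+CE^{6/5}.
\]
Choose $\theta$ so that $C\theta\le1/8$, and put $C_0=8C_\theta$. For small $\kappa$ and $E_0$, the last two terms add up to at most $E/4$.
\end{proof}

We are ready to prove Lemma \ref{harnack}. Put $E_k=2^{-k}E_0$. Take $E_0$ so small that $7\sum_kE_k^{1/100}<1$ and $C\sum_kE_k^{2/5}<\kappa$. For small $\epsilon$ we have $\EE(0,2)\le E_0$.

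Start from the pair $p^0=0$ on $Q_2$, and apply Lemma \ref{step} for as long as $E_k\ge C_0L\,T(J)$. This produces $\kappa$-pairs $p^k$ on rectangles $Q_{t_k}\supset Q_1$ with
\[
T([-L,L])\le\EE(p^k,t_k)\le E_k .
\]
If $T(J)>0$, the process stops at some $k$ with $E_k<C_0L\,T(J)$, which gives (a). If $T(J)=0$, it continues forever. Then $T(J_1)=0$, so $V=|G_1|+|G_2|$ over $J_1$. Also $p_i^k\to u_i$ on $Q_1$, so $(u_1,u_2)$ is itself a $\kappa$-pair. This gives (b), and (a) in this case. \qed

\section{Proof of Theorem \ref{main} (A) and (B)}

We first prove Theorem \ref{ray} when $\CC$ is the only tangent cone. Let the ordinary ray be the positive $y$-axis. Choose $X$ and an even integer $m>4$ such that $\CC=X$ in $\{|x|<4,\ y>m-4\}$. Let $K\ge 2$ be a power of two with $K\ge2C_0m$, and put $L=Km-m/2$.

For all small $s=2^{-k}$, Lemma \ref{harnack} applies to $s^{-1}V$, translated so that $[-L,L]$ corresponds to $ms\le y\le2Kms$. We record the stopping intervals, and $T$, in the original coordinates. On $[Kms,2Kms]$ the units $s$ and $Ks$ give the same stopping intervals. Indeed, for small $s$ all intervals there with lengths between $2^{-10}s$ and $2^{-10}Ks$ are good. Also, the restriction on the centers plays no role, because they stay near the axis (see the proof of Lemma \ref{sheets}).

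Put $\tau(s)=s^{-2}T([ms,2ms])$. Lemma \ref{harnack}(a), with $J$ corresponding to $[ms,(m+1)s]$, gives
\begin{equation}\label{growth}
\tau(Ks)\le\frac{C_0Km}{K^2}\,\tau(s)\le\frac12\,\tau(s).
\end{equation}
But $\tau(s)\to0$ as $s\to0$, since $s^{-1}V\to\CC$. Hence $\tau(s)\le2^{-j}\tau(K^{-j}s)\to0$, and $\tau(s)=0$ for all small $s$.

By Lemma \ref{harnack}(b), $V$ is a sum of two crossing minimal graphs in each of the tubes $\{|x|<s/2,\ ms<y<2Kms\}$. The graphs agree on overlaps, since they are distinguished by their tangent planes. The tubes cover a conical neighborhood of the ray near $0$. This proves Theorem \ref{ray} in this case. An embedded surface has no crossing, so (A) follows.

For (B) we need the following.

\begin{lemma}\label{euler}
Let $\CC\in\VV(\R^3)$ be a nonzero cone of multiplicity one. Then either $\CC$ is a union of half-planes with a common boundary, or it has at least six ordinary rays.
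\end{lemma}

\begin{proof}
Let $\Gamma\subset S^2$ be the link, and disregard vertices of degree two. If no vertex remains, $\Gamma$ is one great circle. Otherwise each vertex has even degree at least four. By balancing, consecutive edges there make an angle less than $\pi$. By the Gauss--Bonnet formula every face is then a disk, so $\Gamma$ is connected. Each face has at least two corners, and a face with exactly two is a lune with antipodal vertices $\pm e$.

Suppose there is a lune. Then longitude about $e$ is a single valued function on $\Gamma\setminus\{\pm e\}$. An edge that is not part of a meridian avoids $\pm e$, and longitude is strictly monotone on it. If there were such edges, the maximum of longitude over their union would be attained at a vertex. No edge at this vertex would point east, and at least one would point west. This contradicts balancing. So $\Gamma$ consists of meridians, which is the first alternative.

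If there is no lune, the numbers of vertices, edges and faces satisfy $v-e+f=2$ and $3f\le2e$. Hence
\[
\sum_{\text{vertices}}(6-\deg)=6v-2e\ge12 .
\]
Only vertices of degree four contribute positively, and each contributes $2$.
\end{proof}

Under the hypotheses of (B), part (A) and Lemma \ref{euler} show that $\CC$ is a union of half-planes with a common boundary. Their number is even, and by (A) it is not four. If it is two, then $\CC$ is a plane of multiplicity one, and $\overline M$ is smooth at $0$ by Allard's theorem. This proves (B).

\section{Proof of Theorem \ref{main} (C)}

Let $\CC$ be a tangent cone of $V\in\VV(B_1)$ which is a sum of planes as in (C). We show that it is the only tangent cone. This completes the proof of Theorem \ref{ray}, and (C) then follows from (A).

Every cone in $\VV(\R^3)$ close to $\CC$ is again such a sum of planes. Indeed, its density away from $0$ is less than $3$ by upper semicontinuity. So the total multiplicity at each vertex of its link is $2$ or $4$, and the link is a sum of great circles.

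Suppose that $\CC$ is not unique, and fix a small $\epsilon$. As $k\to\infty$, the distance from $2^kV$ to the set of tangent cones tends to zero. So there are ranges $k_0\le k\le k_1$, with $k_0\to\infty$, on which $2^kV$ is within $\epsilon$ of $\CC$ in $B_1$, while $2^{k_0}V\to\CC$ and $2^{k_1}V$ stays at distance at least $\epsilon/2$ from $\CC$. With $2\epsilon$ in place of $\epsilon$, the range can be extended by any fixed number of steps. Below, $o(1)$ refers to $k_0\to\infty$ and is uniform on the extended range.

Carry out the construction of Lemma \ref{sheets} along every ray of $\CC$, throughout this range of scales. We obtain a Lipschitz function $u_i$ on an annulus in each plane of $\CC$. Let $D_k$ be the annulus with radii $2^{-k-1}$ and $2^{-k+1}$. We take
\[
e_k^2=\min_{p_i\text{ linear}}\ \sum_i\int_{D_k}\Big(2^{4k}(u_i-p_i)^2+2^{2k}|\nabla(u_i-p_i)|^2\Big),
\]
and we let $\tau_k$ be the sum over all rays of $2^{2k}T([2^{-k-1},2^{-k+1}])$. Since $2^kV$ is $o(1)$-close to a sum of planes near $\CC$, both $e_k$ and $\tau_k$ are $o(1)$. The derivation of (\ref{growth}) used only closeness to $\CC$. Therefore
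\begin{equation}\label{tdecay}
\tau_k\le o(1)\,2^{-c(k_1-k)} .
\end{equation}

We claim that there are $n$ and $C_1$ such that, for large $k_0$ and $k_0\le k\le k_1$,
\begin{equation}\label{three}
e_k\le\tfrac12\max_{|j-k|\le n}e_j+C_1\max_{|j-k|\le n}\tau_j^{1/2}.
\end{equation}
Fix $n$, to be chosen below, and suppose that no $C_1$ works. After rescaling to $k=0$, we have a sequence with $\mu=\max_{|j|\le n}e_j\to0$, $e_0>\mu/2$ and $\tau_j=o(\mu^2)$ for $|j|\le n$. Let $p_i$ be the minimizers for $e_0$, and put $w_i=u_i-p_i$. Their slopes are at most some $\kappa$ that tends to zero with $\epsilon$.

The functions $w_i/\mu$ are bounded in $H^1$ on $\bigcup_{|j|\le n}D_j$. On $D^*=D_{-1}\cup D_0\cup D_1$ the bound is independent of $n$. A subsequence converges weakly in $H^1$ and strongly in $L^2$. By (\ref{linear}) in the Appendix, each limit solves a constant coefficient equation, so it is harmonic after a linear change of variables. Expand it in the modes $1$, $\log r$, and $r^{\pm j}e^{\pm ij\vartheta}$ with $j\ge1$. Relative to $r$, each mode other than the linear ones grows at least like $2^{n}$ toward one end of the annulus. The limit is also orthogonal to the linear functions in $H^1(D_0)$. So its $L^2$ norm on $D^*$ is at most $Cn2^{-n}$.

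Now use (\ref{dilation}), with a fixed small $\delta$, in boundedly many tubes covering the rays in $D_0$. Condition (\ref{near}) holds because $\mu\to0$. Away from the rays use Caccioppoli's inequality. We get
\[
\limsup\frac{e_0^2}{\mu^2}\le C(\kappa+\delta)+C_\delta\,n2^{-n}.
\]
This is less than $1/4$ if $\epsilon$ and $\delta$ are small and then $n$ is large. The contradiction proves (\ref{three}).

Choose $\gamma<1$ so close to $1$ that $\gamma^{-n}\le3/2$ and, by (\ref{tdecay}), $\tau_k^{1/2}\le o(1)\gamma^{k_1-k}$. Let $A$ be the maximum of $e_k/(\gamma^{k-k_0}+\gamma^{k_1-k})$ over $k_0-n\le k\le k_1+n$. If it is attained outside $[k_0,k_1]$, then $A=o(1)$. Otherwise (\ref{three}) gives $A\le\frac34A+o(1)$. In either case $\sum_ke_k=o(1)$.

The minimizing linear functions at consecutive scales differ by at most $C(e_k+e_{k+1})$. So $2^{k_1}V\to\CC$, contrary to the choice of $k_1$. This proves (C).

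\section{Appendix}

Here we give the proofs omitted from the section of preliminary results.

\begin{proof}[Proof of Lemma \ref{sheets}]
Write $\omega$ for quantities that tend to zero with $\eta$. Let $I$ be good, and put $z_I=(x_I,y_I)$. By (V2), $\spt V\cap B_{99\ell_I}(z_I)$ is within $\omega\ell_I$ of $z_I+(\Pi_1\cup\Pi_2)$. Outside $\{|x-x_I|\le\omega\ell_I\}$ it consists of four multiplicity one minimal graphs of slope at most $\omega$ over the four half-planes. Call these the \emph{wings} of $I$.

Let $\mathcal G$ be the family of good intervals all of whose ancestors are good. For small $\epsilon$ it contains the intervals of length $2^{-10}$, and their centers satisfy $|x_I|\le\omega\ell_I$. The center of any smaller $I\in\mathcal G$ is within $\omega\ell_I$ of the center of its parent. Indeed, by induction, near the level $y_I$ and away from the parent's axis, $V$ consists of wings of the ancestors, and these contain no approximate crossing.

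\emph{The two kinds.} Let $I$ be a stopping interval of length $\ell$. Let $x_0$ be the center of its parent, and put $z=(x_0,y_I)$. We claim that the following holds if $c_\theta$ is small and $I$ is not of the first kind. There is a pair of planes $X'$, crossing along a line parallel to the $y$-axis, such that $\spt V\cap B_{120\ell}(z)$ is within $\theta^2\ell$ of $X'$. Outside the $\theta^2\ell$-neighborhood of that line, $V$ consists there of four graphs of slope at most $\theta$ over $X'$.

If not, rescale to $\ell=1$ and let $c_\theta\to0$. By (V1) we get a limit in $\VV(B_{150})$ with $\nu_y=0$ almost everywhere. Being stationary, it is a cylinder over a planar network. As the parent was good, this network consists, outside a small disk, of four segments of multiplicity one, with directions close to those of $X$. Extend the segments to rays. By monotonicity the density is at most $2$ everywhere, and equality at a point makes the network a cone. Every vertex has even total multiplicity. So if the network were not a cone it would consist of two disjoint lines, which is impossible because they are not parallel. Thus it is a pair of crossing lines, and the claim follows from (V2).

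The planes of $X'$ are within angle $\omega$ of those of $X$. Since $I$ is not good, one of them differs from the corresponding $\Pi_i$ by an angle at least $c\eta$. We say that such an $I$ is of the second kind.

\emph{The graphs.} Let $N_i$ be the union of the following pieces of $V$, taking in each case the two that are nearly parallel to $\Pi_i$:
\begin{itemize}
\item the graphs given by (V2) in $\{2^{-10}\le|x|\le7/2,\ |y|\le L+3\}$;
\item for $I\in\mathcal G$, the wings of $I$ in $\{\ell_I\le|x-x_I|\le10\ell_I,\ y\in I\}$;
\item for $I$ of the second kind, the graphs over $X'$ in $\{y\in I\}$, at distance between $\theta\ell_I$ and $10\ell_I$ from the axis of $X'$.
\end{itemize}
Take $\theta$ small compared with $\eta$. Tangent planes along $N_i$ are within $C\omega$ of $\Pi_i$, so $N_1$ and $N_2$ are disjoint. Moreover, in $B_{99\ell_I}(z_I)$ for $I\in\mathcal G$, each point of $N_i$ is within $C\omega\ell_I$ of $z_I+\Pi_i$. This is because it is either near the axis or on a wing of the correct direction.

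We check that $|(z-z')\cdot n_i|\le C\omega|z-z'|$ for $z,z'\in N_i$. Suppose that $z$ lies in the piece attached to $I$. If $|z-z'|\ge c\ell_I$, apply the last remark to an ancestor of length comparable to $|z-z'|$. If the distance is smaller and $I\in\mathcal G$, then $z$ and $z'$ lie on the same wing. If it is smaller and $I$ is of the second kind, then either they lie on the same graph, or $|z-z'|\ge c\theta\ell_I$ and both are within $\theta^2\ell_I$ of the same plane of $X'$. The first piece, and distances of order one, are covered by the closeness of $V$ to $X$.

So for small $\eta$ the set $N_i$ lies on the graph of a $\frac12$-Lipschitz function $u_i$, which we extend to all of $\Pi_i$.

The pieces of successive generations overlap. Hence, over a stopping interval $I$, the core lies in a tube of radius $C\ell_I$, and in a tube of radius $C\theta\ell_I$ for the second kind. Both graphs meet this tube. Covering it by balls and using monotonicity gives the bounds on $b$. At a level $y$ in no stopping interval, the core is the single point to which the centers converge. These points lie in $G_1\cap G_2$, which is a Lipschitz curve when the extensions are taken $C\omega$-Lipschitz. This proves (a).

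For the second kind, $|\nabla u_i|\ge c\eta$ on the graphs over the tilted plane of $X'$, which completes (b). Finally, as $\epsilon\to0$ the $u_i$ are uniformly Lipschitz and converge smoothly to zero away from the axis. This gives (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{replace}]
We first show that for $\zeta\in C^3_c(Q_t)$,
\begin{equation}\label{linear}
\Big|\int Da(\nabla p_i)\nabla w_i\cdot\nabla\zeta\Big|\le C\|\zeta\|_{C^3}\,\EE(p,t).
\end{equation}
Take $i=1$. If $\zeta$ is supported in $\{|\xi|>1/4\}$, this follows by subtracting the equations for $u_1$ and $p_1$. So by a partition of unity we may assume that $\zeta$ is supported in $\{|\xi|<1/2\}$.

Let $Y=\zeta(\pi_1z)\chi(h_1)Z_1$, where $\chi$ is a fixed cutoff supported in $(-1/4,1/4)$ with $\chi(0)=1$. Then $f_Y=\zeta$ on the graph of $p_1$, and $f_Y=0$ on the graph of $p_2$. Stationarity and Lemma \ref{sheets}(a) give
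\[
\big|\delta|G_1|(Y)+\delta|G_2|(Y)\big|\le C\|\zeta\|_{C^1}T(J_t).
\]
Now (\ref{linear}) follows from (\ref{taylor}).

We drop the index $i$. Put $\lambda=E^{1/10}$, and denote mollification at scale $\lambda$ by a subscript. On $Q_{t-\delta}$ we have
\[
\|w-w_\lambda\|_{L^2}\le C\lambda E^{1/2},\qquad\|\nabla w_\lambda\|_{L^\infty}\le C\lambda^{-1}E^{1/2}.
\]
Let $\zeta\in H^1_0(Q_{t-\delta})$ with $\|\nabla\zeta\|_{L^2}=1$. Poincar\'e's inequality in the variable $\xi$ gives $\|\zeta_\lambda\|_{C^3}\le C\lambda^{-4}$. Since $Da(\nabla p)$ is Lipschitz, moving the mollifier from $w$ to $\zeta$ costs at most $C\lambda E^{1/2}$. So Taylor's formula and (\ref{linear}) give
\begin{equation}\label{residual}
\Big|\int a(\nabla p+\nabla w_\lambda)\cdot\nabla\zeta\Big|\le C\big(\lambda^{-1}E+\lambda E^{1/2}+\lambda^{-4}E\big)\le CE^{3/5}.
\end{equation}

Modify $W$ outside $\{|q|\le1\}$ so that it is smooth, with Hessian bounded above and below. Let $p'$ minimize the modified functional on $Q_{t-\delta}$, with the boundary values of $p+w_\lambda$. Uniform convexity and (\ref{residual}) give
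\[
\|p'-p-w_\lambda\|_{H^1}\le CE^{3/5}.
\]
This implies the first two estimates of the lemma.

Consider a disk of radius $\delta$ centered in $Q_{t-2\delta}$, rescaled to unit size. There $p$ and $p'$ solve the same smooth uniformly elliptic equation and have bounded energy. So their derivatives of all orders are bounded in the interior, and $p'-p$ solves a linear equation with smooth coefficients. Scaling back,
\[
\|p'-p\|_{C^5(Q_{t-2\delta})}\le C\delta^{-6}\|p'-p\|_{L^2}\le C\delta^{-6}E^{1/2}\le CE^{2/5}.
\]
In particular $|\nabla p'|<1$ on $Q_{t-2\delta}$, so $p'$ solves the minimal surface equation there.
\end{proof}

\end{document}
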